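\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathscr M}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\pgr}{p_{\mathrm{unif}}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness of the scaling limit of bipartite planar maps\\ with a prescribed degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a uniformly random bipartite planar map with given face degrees. Marzouk showed that such maps are always tight once rescaled, and identified their limit when no inner face is macroscopic. We prove that they converge in distribution, in the Gromov--Hausdorff--Prokhorov topology, whenever the rescaled degrees converge. There is no condition on the macroscopic faces, and the limit is an explicit quotient of a labelled looptree. This identifies all the subsequential limits of the model and implies the uniqueness of the L\'evy maps of Kortchemski \& Marzouk, with or without a Gaussian part. The proof rests on an estimate on geodesics in maps with finitely many faces which is uniform in the number and the degrees of these faces. It does not use the uniqueness of the Brownian sphere or of the stable carpets and gaskets, and recovers both.
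\end{abstract}

\section{Introduction}

Scaling limits of random planar maps are usually established in two steps. An encoding by labelled trees first gives tightness, and one must then show that all subsequential limits agree. The second step was achieved by Le~Gall~\cite{LG13} and Miermont~\cite{Mie13} for the Brownian sphere, and by Curien, Miermont \& Riera~\cite{CMR} for stable Boltzmann maps. Here we carry it out for bipartite maps with arbitrary prescribed face degrees.

\subsection{Model and main results}

For every $n\ge1$, let $f_{n,1}\ge f_{n,2}\ge\dots$ be nonnegative integers with a finite positive sum. Let $M_n$ be a uniformly random rooted planar map whose face degrees are the nonzero terms among the $2f_{n,i}$. We equip its vertex set $V(M_n)$ with the graph distance $\dgr$ and the uniform probability measure $\pgr$, and set
\[\sigma_n^2=\sum_{i\ge1}f_{n,i}(f_{n,i}-1).\]
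This is the model of Marzouk~\cite{Mar22}, except that the boundary is treated here as one more face, which does not change the law of the metric measured space. We always assume that $\sigma_n\to\infty$, which amounts to asking that the number of vertices tends to infinity.

By~\cite[Theorem~1]{Mar22}, the spaces $\sigma_n^{-1/2}M_n$ are tight. By~\cite[Theorems~2 and~3]{Mar22}, if all the faces but one have degree $o(\sigma_n)$, then the possible limits are the Brownian sphere, disks and tree. The case of large faces is left open there. It was taken up by Marzouk~\cite{Mar24} under the assumption
\begin{equation}\label{eq:hyp}
\sigma_n^{-1}f_{n,i}\mathop{\longrightarrow}_{n\to\infty}\theta_i\qquad\text{for every }i\ge1,
\end{equation}
and the limit objects were also studied by Blanc-Renaudie~\cite{BR}. The sequence $\theta$ belongs to the set $\Theta$ of nonincreasing nonnegative sequences with $\sum_i\theta_i^2\le1$, which is compact for the product topology. Under~\eqref{eq:hyp}, the labelled trees which code the maps converge, but the maps themselves were only shown to converge along subsequences.

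In Section~\ref{sec:continuum} we associate with each $\theta\in\Theta$ a random compact metric measured space $\MM^\theta$, by the same formula as for the Brownian sphere.

\begin{thm}\label{thm:main}
Under~\eqref{eq:hyp}, the convergence in distribution
\[\big(V(M_n),(2\sigma_n)^{-1/2}\dgr,\pgr\big)\mathop{\longrightarrow}^{(d)}_{n\to\infty}\MM^\theta\]
holds in the Gromov--Hausdorff--Prokhorov topology. The law of $\MM^\theta$ depends continuously on $\theta\in\Theta$.
\end{thm}

Every sequence of degrees satisfies~\eqref{eq:hyp} along a subsequence, so the spaces $\MM^\theta$ are exactly the possible limits. One can therefore drop the assumption altogether.

\begin{cor}\label{cor:all}
Set $\theta^n_i=(f_{n,i}-1)_+/\sigma_n$. For any degree sequences with $\sigma_n\to\infty$, the Prokhorov distance between the laws of $(V(M_n),(2\sigma_n)^{-1/2}\dgr,\pgr)$ and $\MM^{\theta^n}$ tends to $0$.
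\end{cor}

The theorem also applies to random degrees, and thus to Boltzmann maps.

\begin{cor}\label{cor:mix}
Suppose that the degrees of $M_n$ are random and that $M_n$ is uniform given them. Suppose that, for some $a_n\to\infty$, the sequence $a_n^{-1}(\sigma_n,f_{n,1},f_{n,2},\dots)$ converges in distribution for the product topology to $(\Sigma,\Sigma\theta_1,\Sigma\theta_2,\dots)$, where $\Sigma>0$ and $\theta\in\Theta$ are random. Then $(V(M_n),(2a_n)^{-1/2}\dgr,\pgr)$ converges in distribution to $\MM^\theta$ with its distance multiplied by $\Sigma^{1/2}$.
\end{cor}

By Kallenberg's convergence criterion for exchangeable increments~\cite{Kal73}, this hypothesis holds whenever the {\L}ukasiewicz paths of the maps, divided by $a_n$, converge to an excursion of a L\'evy process. Hence no extraction is needed in the definition of the \emph{L\'evy maps} of Kortchemski \& Marzouk~\cite{KM}, which answers the first open question of that paper. Likewise, none is needed for the stable Boltzmann maps of~\cite[Section~6]{Mar22} when the rescaled perimeter converges.

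To our knowledge, uniqueness was previously known in the Brownian regimes~\cite{LG13,Mie13,BM17,Mar22}, for quadrangulations with finitely many boundaries~\cite{BM22}, and for the stable Boltzmann maps of Le~Gall \& Miermont~\cite{LGM11} by~\cite{CMR}. In the last case $\theta$ is given by the jumps of a stable excursion. Theorem~\ref{thm:main} requires no self-similarity, no regularity of $\theta$, and no relation between the large faces and the Brownian part.

\subsection{Strategy of the proof and further discussion}

Any subsequential limit distance $D$ is bounded above by the distance $D^*$ of $\MM^\theta$, and the law of the $D$-distance between two random points is known. By Le~Gall's re-rooting argument~\cite{LG13}, it suffices to show that $D^*$ has the same two-point law. This is a statement about $\theta$ only, so we may prove it with any convenient approximation. We use maps with a fixed number $k$ of very large faces. For these the identity $D=D^*$ is elementary, because a geodesic consists of at most $k$ \emph{links}, each of which moves towards the distinguished vertex and then away from it. What we must prove is that a number of links which does not depend on $k$ gives almost the same length.

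Approximating a geodesic by such links, and repairing the rest by comparing volumes of balls, is the common strategy of~\cite{LG13,Mie13,CMR}. We also borrow from Miermont~\cite{Mie13} the idea of counting geodesic stars with a multi-pointed bijection and of ruling them out by shortcuts. What makes uniform bounds possible here is that, with finitely many faces, the stars can be counted one by one. Cutting the map open at a star yields an ordinary labelled looptree with three marked points carrying the same label, a surgery similar to that used by Chapuy~\cite{Cha10} in higher genus. The three branches of this looptree are dominated by i.i.d.\ sequences, as for the $p$-trees of Camarri \& Pitman~\cite{CP00}, and Sparre Andersen's theorem controls their labels whatever the degrees. The volumes of balls are bounded by a Cameron--Martin argument.

We do not treat maps with odd degrees. Nor do we study the topology of $\MM^\theta$, or whether its law determines $\theta$.

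\subsection{Organisation of the paper}

Section~\ref{sec:coding} recalls the coding of maps, defines $\MM^\theta$, and states the main estimate, Theorem~\ref{thm:uniform}, together with the two propositions behind it. Section~\ref{sec:conv} deduces the results above from these propositions. They are proved in Section~\ref{sec:loop}, on volumes, and Section~\ref{sec:geod}, on geodesics. The appendix contains a lemma on the coding paths.

\section{Planar maps as labelled looptrees}\label{sec:coding}

\subsection{The bijection}

Call \emph{cactus} a planar map with two kinds of faces, \emph{loops} and \emph{outer faces}, in which each edge separates a loop from an outer face. By a corner we always mean a corner of an outer face. An integer labelling $\ell$ of the vertices is \emph{good} if its increments clockwise around each loop are at least $-1$. Given such a labelling, add in each outer face a vertex whose label is the smallest label of this face minus one. Join each corner to its \emph{successor}, which is the next corner of the same face with a smaller label, or the added vertex if there is none. Then erase the edges of the cactus.

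\begin{lem}[{\cite[Theorem~1]{BFG14}, extending \cite{BDG04,Mie09}}]\label{lem:bij}
This construction is a bijection from cacti with a good labelling onto planar maps whose vertices carry integer labels that differ by exactly one along each edge. Loops of length $p$ correspond to faces of degree $2p$, and the added vertices are the local minima of the labels.
\end{lem}

The edges descending from a vertex thus correspond to its corners. We shall often use the following fact.
\begin{equation}\label{eq:merge}
\parbox{.85\linewidth}{If $\mu$ is the smallest label on a contour arc joining two corners of an outer face, then the chains of successors of these corners meet at a vertex with label $\mu-1$.}
\end{equation}

A cactus with a single outer face is a \emph{looptree}. A vertex with several corners is then called a \emph{pinch vertex}. The associated map has a single local minimum $x_\star$, and the labels are the distances to $x_\star$ up to a shift. The map $M_n$, pointed at a uniform vertex $x_\star$, is thus coded by a uniform looptree with loop lengths $f_{n,i}$. The labels around its loops are independent bridges of the random walk with step law $\P(\xi=i)=2^{-i-2}$, $i\ge-1$, which has variance $2$.

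\subsection{Scaling limits of the coding paths}\label{sec:continuum}

Let $e_n=\sum_if_{n,i}$ and list the corners $c_0,\dots,c_{e_n}=c_0$ in contour order. Let $W(i)$ be the number of edges, not yet visited at time $i$, of the loops already entered. This is the {\L}ukasiewicz path. Its increments are at least $-1$, and for $i<j$ the corners $c_i$ and $c_j$ belong to the same vertex if and only if $W(i)=W(j)=\min_{[i,j]}W$. Set
\[X^n_t=\frac{W(\lfloor e_nt\rfloor)}{\sigma_n},\qquad Z^n_t=\frac{\ell(c_{e_nt})-\ell(c_0)}{\sqrt{2\sigma_n}},\qquad D_n(s,t)=\frac{\dgr(c_{e_ns},c_{e_nt})}{\sqrt{2\sigma_n}},\]
where $Z^n$ and $D_n$ are interpolated between integer times. C\`adl\`ag paths are extended by $0$ on $[-1,0)$ and we use the Skorokhod topology.

For $\theta\in\Theta$, put $\theta_0=(1-\sum_{i\ge1}\theta_i^2)^{1/2}$ and
\[B_t=\theta_0\mathbf b_t+\sum_{i\ge1}\theta_i(\1_{\{\tau_i\le t\}}-t),\]
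where $\mathbf b$ is a Brownian bridge and the $\tau_i$ are uniform on $[0,1]$, all independent. Let $X$ be the Vervaat transform of $B$, that is, its cyclic shift at its infimum. For a continuous function $Z$ and $s\le t$, set
\[D_Z(s,t)=D_Z(t,s)=Z_s+Z_t-2\max\Big\{\min_{[s,t]}Z,\min_{[0,s]\cup[t,1]}Z\Big\}.\]
Throughout, $U,U_1,U_2,\dots$ are uniform on $[0,1]$ and independent of each other and of the rest.

\begin{prop}[{\cite[Theorems~7.9 and~7.12]{Mar24}}]\label{prop:known}
Under~\eqref{eq:hyp}, the pair $(X^n,Z^n)$ converges in distribution to a pair $(X,Z)$ whose law depends only on $\theta$, where $Z$ is continuous. Every subsequence has a further subsequence along which $D_n$ converges jointly, for the uniform topology, to a continuous pseudo-distance $D\le D_Z$. Along it, the rescaled maps converge to $[0,1]/\{D=0\}$, equipped with $D$ and the image of the Lebesgue measure. Moreover
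\begin{equation}\label{eq:reroot}
\big(D(U,U_i)\big)_{i\ge1}\overset{(d)}{=}\big(Z_{U_i}-\min Z\big)_{i\ge1}.
\end{equation}
\end{prop}

The process $Z$ is the Gaussian field on the looptree coded by $X$. We only need its explicit form in the case of Section~\ref{sec:finite}. The identity~\eqref{eq:reroot} expresses that $x_\star$ is a uniform vertex. The proof in~\cite[Section~3.1]{Mar22} for one point applies to any number of points.

For $s<t$, write $s\sim t$ and $t\sim s$ if $\inf_{[s,t)}X=X_{t-}\in\{X_{s-},X_s\}$, and let also $s\sim s$. A \emph{chain of order $K$} from $s$ to $t$ is a sequence of \emph{links} $(s_1,t_1),\dots,(s_K,t_K)$ with $s_1=s$, $t_K=t$ and $t_j\sim s_{j+1}$ for $j<K$. The \emph{cost} of a link is $D_Z(s_j,t_j)$, and that of a chain is the sum over its links. Let $D^{(K)}(s,t)$ be the smallest cost of such a chain, and set
\[D^*=\inf_{K\ge1}D^{(K)}.\]
This is a pseudo-distance bounded by $D_Z$, hence continuous. We define $\MM^\theta$ as the quotient $[0,1]/\{D^*=0\}$, equipped with $D^*$ and the image of the Lebesgue measure. Chains in a discrete looptree are defined likewise, two times being identified when their corners belong to the same vertex. The next lemma is proved in the appendix.

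\begin{lem}\label{lem:ident}
\textup{(i)} If discrete or continuum pairs $(X^j,Z^j)$ converge to $(X,Z)$, then any limit of chains of order $K$ for $(X^j,Z^j)$ is a chain for $(X,Z)$, and the costs of the links converge.

\textup{(ii)} In Proposition~\ref{prop:known}, we have $D\le D^*$ almost surely.
\end{lem}

\subsection{Uniform estimates for finitely many faces}\label{sec:finite}

Say that $\theta$ is \emph{finite} if $\theta_0=0$ and the number $k$ of nonzero terms satisfies $3\le k<\infty$. We then let $S=\sum_i\theta_i\ge1$, and we let $M^N$ be a uniform map with $k$ numbered faces, of degrees $2\lfloor N\theta_i\rfloor$. These maps satisfy~\eqref{eq:hyp} as $N\to\infty$, with $\sigma\sim N$.

Their limit $(X,Z)$ has a simple description. Take $k$ circles, the loops, with lengths $\theta_i$ and each with a base point. One base point is the root, and each of the others is glued to a point of another loop. The random looptree $\LL$ is distributed according to the Lebesgue measure on those gluings which are tree-like, normalised to be a probability. Its \emph{mass measure} is the length measure divided by $S$, and we denote its geodesic distance by $d_\LL$. We follow its contour at speed $S$. Then $X_t$ is the unvisited length of the loops already entered, and $Z$ reads independent Brownian bridges placed on the loops. The law of $\LL$ is invariant under reflection and under moving the root along the contour.

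\emph{From now on, $c$ and $C$ denote positive constants, which may change from line to line and depend neither on $\theta$ nor on $k$.}

\begin{thm}\label{thm:uniform}
For every finite $\theta$ and every $K\ge1$,
\[\P\big(D^{(K)}(U_1,U_2)>D^*(U_1,U_2)+CK^{-c}\big)\le CK^{-c}.\]
\end{thm}

The scales of the model are described by the functions
\[Q(r)=\sum_i\theta_i(\theta_i\wedge r),\quad A(r)=\sum_{i:\,\theta_i\le r}\theta_i^2,\quad\lambda(r)=\frac{Q(r)}r,\quad m(r)=\frac S{\lambda(r)},\quad v(r)=\frac r{\lambda(r)}.\]
The function $Q$ is nondecreasing and bounded by $1$. The function $\lambda$ is nonincreasing and bounded by $S$, with $\lambda(1)=1$ and $-\lambda'(r)=A(r)/r^2$. It follows that
\begin{equation}\label{eq:scales}
\begin{gathered}
1\le m(r)\le S\quad\text{and}\quad r^2\le v(r)\le r\qquad(r\le1),\\
m(tr)\le t\,m(r)\quad\text{and}\quad v(tr)\le t^2v(r)\qquad(t\ge1).
\end{gathered}
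\end{equation}
For quantities indexed by a finite $\theta$ and by $r\in(0,1/2]$, we write $F\prec G$ if for all $\eta,p>0$ we have $\P(F>r^{-\eta}G)\le C_{\eta,p}r^p$, uniformly in $\theta$ and $r$.

\begin{prop}\label{prop:volume}
We have
\[\textup{(i)}\ \max_{|s-t|\le v(r)}|Z_s-Z_t|\prec\sqrt r,\qquad\qquad\textup{(ii)}\ \sup_s\Leb\{t:D^*(s,t)\le\sqrt r\}\prec v(r).\]
\end{prop}

We shall see in Lemma~\ref{lem:finite} that $D^*=D^{(k+2)}$. Let $\mathcal R_\eps$ be the minimum of $\sum_j\big(D_Z(s_j,t_j)\wedge\eps\big)$ over the chains of order $k+2$ from $U_1$ to $U_2$ which have cost $D^*(U_1,U_2)$.

\begin{prop}\label{prop:links}
There exists $\beta\in(0,1)$ such that $\E[\mathcal R_\eps]\le C\eps^\beta$ for every finite $\theta$ and every $\eps\le1$.
\end{prop}

\section{Convergence of random maps}\label{sec:conv}

\subsection{Maps with finitely many faces}

\begin{lem}\label{lem:finite}
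Let $\theta$ be finite. For the maps $M^N$, every subsequential limit satisfies $D=D^*=D^{(k+2)}$. In particular~\eqref{eq:reroot} holds with $D^*$ in place of $D$.
\end{lem}

\begin{proof}
The looptree of $M^N$ has at most $k-1$ pinch vertices. They cut any geodesic of the map into at most $k$ pieces. A vertex in the interior of a piece has at most one descending edge. So each piece goes down a chain of successors, starting from a corner $c$, until it reaches a label $\mu$, and then goes up a chain of successors to a corner $c'$. Either part may be empty.

The labels on one of the two contour arcs between $c$ and $c'$ are then at least $\mu$, so the cost of the link $(c,c')$ is at most the length of the piece. Adding two links of cost zero to adjust the end corners, we obtain a chain of order $k+2$ whose cost is at most the length of the geodesic. Lemma~\ref{lem:ident} now gives $D^*\le D^{(k+2)}\le D\le D^*$.
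\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\eps\le1/2$ and $r=\eps^2$. Split $[0,1]$ into $\lceil1/v(r)\rceil\le2\eps^{-4}$ equal intervals, called windows, and let $\omega$ be the largest oscillation of $Z$ on a window. A window which meets a $D^*$-ball of radius $\eps$ is contained in the concentric ball of radius $\eps+2\omega$. By Proposition~\ref{prop:volume} and~\eqref{eq:scales}, we have $\omega\prec\eps$, and the largest number $\Lambda$ of windows that meet a ball of radius $\eps$ satisfies $\Lambda\prec1$.

Take a chain that realises $\mathcal R_\eps$. Its points $s_j$ are covered by at most $1+\mathcal R_\eps/\eps$ balls of radius $\eps$: start a new ball whenever the cost accumulated since the last centre reaches $\eps$. They therefore lie in at most $\Lambda(1+\mathcal R_\eps/\eps)$ windows.

Now let $j$ be the last index such that $s_j$ is in the window of $s_1$. Replace the first $j-1$ links by the single link $(s_1,s_j)$, which costs at most $2\omega$, keep $(s_j,t_j)$, and repeat from $s_{j+1}$. Each window is used at most once. We obtain a chain of order at most $4\eps^{-4}$ and of cost at most
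\[D^*(U_1,U_2)+2\omega\Lambda(1+\mathcal R_\eps/\eps).\]
By Proposition~\ref{prop:links} and Markov's inequality, the last term is at most $\eps^{\beta/2}$ outside an event of probability $C\eps^{\beta/4}$.
\end{proof}

\subsection{General degree sequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $\theta\in\Theta$ arises in~\eqref{eq:hyp}. A diagonal argument and Proposition~\ref{prop:known} thus show that the law of $(X,Z)$ is continuous in $\theta$. The finite parameters are dense in $\Theta$: keep the first terms of $\theta$, slightly reduced, and spread what remains of the sum of squares over many small equal terms.

Fix $\theta$ and take finite parameters $\theta^j\to\theta$, coupled so that $(X^j,Z^j)\to(X,Z)$ almost surely. Let $\phi(x)=x/(1+x)$. Using in turn Lemma~\ref{lem:ident}(i) with Fatou's lemma, Theorem~\ref{thm:uniform}, and Lemma~\ref{lem:finite}, we get for every $K$
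\begin{align*}
\E[\phi(D^*(U_1,U_2))]&\le\liminf_j\E[\phi(D_j^{(K)}(U_1,U_2))]\le\liminf_j\E[\phi(D^*_j(U_1,U_2))]+CK^{-c}\\
&=\E[\phi(Z_U-\min Z)]+CK^{-c}.
\end{align*}
Now let $M_n$ satisfy~\eqref{eq:hyp} and let $D$ be any subsequential limit. Letting $K\to\infty$ and using~\eqref{eq:reroot}, we find
\[\E[\phi(D^*(U_1,U_2))]\le\E[\phi(D(U_1,U_2))].\]
Since $D\le D^*$, we have $D(U_1,U_2)=D^*(U_1,U_2)$ almost surely, and so $D=D^*$ by continuity. This proves the convergence. The continuity in $\theta$ follows by another diagonal argument.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:all} and~\ref{cor:mix}]
We have $\theta^n\in\Theta$, and along any subsequence on which $\theta^n\to\theta$, both laws in Corollary~\ref{cor:all} converge to that of $\MM^\theta$. We conclude by compactness of $\Theta$. For Corollary~\ref{cor:mix}, assume by Skorokhod's representation theorem that the degrees converge almost surely, and apply Theorem~\ref{thm:main} conditionally on them.
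\end{proof}

\section{Geometry of looptrees with finitely many loops}\label{sec:loop}

In this section and the next one, $\theta$ is finite.

\subsection{A spinal decomposition}

Consider some \emph{root loops}, with total length $\rho$, and $p$ further loops, so that the overall length is $S'$. By Cayley's formula for forests, the set of ways to glue the base points of these $p$ loops without creating a cycle has Lebesgue measure
\begin{equation}\label{eq:cayley}
\rho\,S'^{\,p-1}.
\end{equation}
We call the corresponding probability law the \emph{uniform forest} on the root loops.

A \emph{random bead} is a loop chosen with probability $\theta_i/S$. We denote its length by $f$. It has an entry point and an exit point, separated by an arc of length $uf$ where $u$ is uniform on $[0,1]$, and it carries a Brownian bridge $b$ started at the entry point. Note that
\[f\le1,\qquad\E[f]=1/S,\qquad\E[f\wedge r]=r/m(r).\]
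A \emph{necklace} is a sequence of beads, the exit of each being glued to the entry of the next.

Let $\xi_0$ be the root of $\LL$, and let $\xi_1,\xi_2,\dots$ be independent points sampled from the mass measure. The \emph{core} spanned by some of these points is the union of the loops used by the simple paths between them. Three points span a \emph{central loop} and three necklaces, called \emph{legs}. Leg $j$ has $h_j\ge0$ beads and runs from its \emph{tip} $\xi_j$ to the central loop.

\begin{lem}\label{lem:spine}
Given a core, the other loops form a uniform forest on it. Moreover:
\begin{enumerate}
\item[\textup{(i)}] Given the core spanned by $\xi_0,\dots,\xi_j$, with length $\rho$, the point $\xi_{j+1}$ is joined to a uniform point of this core by an independent necklace. On the event that this necklace has $h\ge0$ beads, its law has density at most $S^{-1}(\rho+f_1+\dots+f_h)$ with respect to that of $h$ i.i.d.\ beads.
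\item[\textup{(ii)}] On the event that the central loop of $\xi_0,\xi_1,\xi_2$ has index $o$ and the legs have $h_0,h_1,h_2$ beads, the law of the core has density
\[S^{-3}\,\theta_o^2\,\rho\,\1_{\{\text{all its loops are distinct}\}}\]
with respect to that of i.i.d.\ beads and uniform gluing points on the central loop. Here $\rho$ is the length of the core.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims follow from~\eqref{eq:cayley}. In (i), let $p$ be the number of loops outside the core. The forest and the point $\xi_{j+1}$ together have measure $\rho S^p$. Choosing the gluing point has measure $\rho$, each bead contributes its length, and the remaining forest contributes $(\rho+f_1+\dots+f_h)S^{p-h-1}$.

In (ii), rooted looptrees with two further points have measure $S^{k+1}$. The central loop contributes $\theta_o^2$, each bead its length, and the forest $\rho S^{k-h_0-h_1-h_2-2}$.
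\end{proof}

\subsection{Labels on forests and necklaces}

Consider a labelled uniform forest on root loops of total length $\rho$, and select some of the root loops, with total length $a$. Their \emph{depth} $\Delta\ge0$ is the largest amount by which a label in a tree glued to them falls below the label of the gluing point of this tree.

\begin{lem}\label{lem:depth}
There is a universal constant $C_0$ such that $\P(\Delta\ge y)\le C_0a/y^2+2a/\rho$ for every $y>0$.
\end{lem}

\begin{proof}
We first choose $C_0$ such that, with $g(z)=C_0/z^2$ for $z>0$, every Brownian bridge $b$ of duration $f$ satisfies
\begin{equation}\label{eq:super}
\E\Big[1-\exp\Big(-\int_0^fg(z+b_s)\dd s\Big)\Big]\le f\,g(z),
\end{equation}
where the integral is taken to be infinite if $z+b$ hits $0$. By scaling we may take $z=1$, and the claim is trivial unless $f\le1/C_0$. Let $I=\int_0^f(1+b_s)^{-2}\dd s$ and $G=\{\|b\|_\infty\le1/2\}$. We have $\P(G^c)\le Cf^2$, and by symmetry of $b$ we have $\E[I\1_G]\le f+Cf^2$. On $G$ we have $4f/9\le I\le4f$, and $1-e^{-x}\le x-x^2/6$ on $[0,4]$. For large $C_0$, the left-hand side of~\eqref{eq:super} is thus at most $C_0f+(CC_0-cC_0^2+C)f^2\le C_0f$.

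Let $S'$ be the overall length. Under a law $\mathbf Q$, glue the base point of each non-root loop independently to a uniform point, allowing cycles. Give the selected root loops the constant label $y$, and explore them and their descendants at unit speed. When a length $l$ has been explored, each undiscovered loop appears at rate $1/(S'-l)$, and these loops have total length at most $S'-l$. Let $J$ be the integral of $g(\text{label})$ over the part which is discovered but not yet explored. We stop, with $J=\infty$, if a discovered loop reaches the label $0$. When a point with label $z$ is being explored, $J$ decreases at rate $g(z)$, so by~\eqref{eq:super} the process $1-e^{-J}$ is a supermartingale. Hence $\mathbf Q(\Delta\ge y)\le C_0a/y^2$.

Let $xS'$ be the total length of the selected loops and their descendants. The uniform forest is $\mathbf Q$ conditioned to have no cycle. By~\eqref{eq:cayley}, this event has probability $\rho/S'$, and conditional probability $(\rho-a)/((1-x)S')$ given the exploration. The law of the exploration under $\P$ therefore has density at most $1/(1-x)$ with respect to $\mathbf Q$. Finally $\E[x]=a/\rho$ under $\P$, since each tree is glued at a uniform point. Thus
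\[\P(\Delta\ge y)\le2\mathbf Q(\Delta\ge y)+\P(x>1/2)\le2C_0a/y^2+2a/\rho,\]
and we rename the constant.
\end{proof}

In view of this lemma, we may give each random bead a \emph{mark} $((C_0+2)f/\upsilon)^{1/2}$, where $\upsilon$ is an independent uniform variable on $[0,1]$. Consider a necklace of i.i.d.\ marked beads whose label starts from $0$. Let $Y_i$ be the label of the exit of the $i$-th bead, and let $\tau=\inf\{i:Y_i<0\}$. The \emph{height} of a bead is the largest absolute value of its labels plus its mark. Let $H_i$ be the largest height of the first $i$ beads.

\begin{lem}\label{lem:beads}
The following bounds hold for all $h\ge0$, $q\ge1$ and $x,y>0$.
\begin{enumerate}
\item[\textup{(i)}] The first $h$ beads are distinct loops with probability at most $Ce^{-ch/S}$. Moreover $\E[(f_1+\dots+f_h)^q]\le C_q(1+h/S)^q$.
\item[\textup{(ii)}] $\P\big(\sum_{i\le h}f_iu_i(1-u_i)\le x\big)\le C\exp(-c(h+1)\lambda(x)/S)$.
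\item[\textup{(iii)}] $\P(\tau>h)\le(1+h)^{-1/2}$, and so $\E[\tau\wedge h]\le2\sqrt h$.
\item[\textup{(iv)}] $\P(H_T\ge y)\le C\,\E[T]/m(y^2)$ for every bounded stopping time $T$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $t=h/S$. A Poisson number of beads with mean $h$ are distinct with probability $\prod_i(1+\theta_it)e^{-\theta_it}\le e^{-ct(t\wedge1)}$, and this Poisson number is at most $h$ with probability at least $1/2$. The moment bound follows from $\E[e^f]\le1+2/S$.

(ii) Use Chernoff's bound, together with $\E[e^{-fu(1-u)/x}]\le1-c\lambda(x)/S$ and $\lambda\le S$.

(iii) The steps of $Y$ are symmetric and have no atom. By Sparre Andersen's theorem~\cite[Section~XII.7]{Fel71}, we have $\P(\tau>h)=4^{-h}\binom{2h}h$.

(iv) Call a bead large if $\|b\|_\infty$ plus its mark exceeds $y/3$. This has probability at most $C\E[f\wedge y^2]/y^2=C/m(y^2)$. If we replace the steps of the large beads by $0$, we get a symmetric walk whose steps have variance at most $\E[f\wedge y^2]$. We conclude by Wald's identity and Doob's inequality.
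\end{proof}

\subsection{Volume of balls in the looptree}

\begin{lem}\label{lem:holder}
The largest $d_\LL$-diameter of the image of a time interval of length $v(r)$ is $\prec r$, and Proposition~\ref{prop:volume}\textup{(i)} holds.
\end{lem}

\begin{proof}
The process $B_s/(1-s)$ is a martingale. For $t=v(r)\le1/2$, we have
\[\E[e^{-B_t/r}]\le\exp\Big(t\sum_i(e^{-\theta_i/r}-1+\theta_i/r)\Big)\le\exp\big(tQ(r)/r^2\big)=e.\]
Doob's inequality gives $\P(\inf_{[0,t]}B\le-x)\le e^{1-x/(2r)}$.

Now take $s<s'$. The quantity $X_s-\inf_{[s,s']}X$ is the length of a path in $\LL$ from the point visited at time $s$ to the point where the ancestral line of $s'$ leaves their last common ancestral loop. The rest of the way to $s'$ is bounded by the same quantity for the mirror image of $\LL$. The law of $d_\LL(s,s+t)$ does not depend on $s$, so we may take $s$ uniform, extending $X$ periodically. In this case $X_{s+\cdot}-X_s$ has the law of $B$. Hence $\E[d_\LL(s,s+v(r))^p]\le C_pr^p$, and by~\eqref{eq:scales},
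\[\E[d_\LL(s,s')^p]\le C_p\,r^p\,\big(|s-s'|/v(r)\big)^{p/2}\qquad\text{whenever }|s-s'|\le v(r).\]
Given $\LL$, the increment $Z_s-Z_{s'}$ is a centred Gaussian with variance at most $d_\LL(s,s')$. By Kolmogorov's criterion, on a fixed interval of length $2v(r)$, the diameter divided by $r$ and the oscillation of $Z$ divided by $\sqrt r$ have bounded moments of all orders. We conclude by a union bound over $O(r^{-2})$ intervals.
\end{proof}

\begin{lem}\label{lem:ball}
The largest mass of a $d_\LL$-ball of radius $r$ is $\prec v(r)$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the ball of radius $r$ around $\xi_0$. We show that its mass has $p$-th moment at most $C_pv(r)^p$. This moment equals $\P(\xi_1,\dots,\xi_p\in\mathcal B)$.

Let $\mathcal C_j$ be the core spanned by $\xi_0,\dots,\xi_j$ and let $\rho_j$ be its length. Let $l_j$ be the sum of $(f\wedge r)/r$ over its loops, so that $\mathcal C_j\cap\mathcal B$ has length at most $2rl_j$. For a random bead and $\kappa>0$, set
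\[w=\exp\big(-f\min(u,1-u)/r+\kappa(f\wedge r)/r\big).\]
Integrating over $u$, we see that there is a universal $\kappa_0$ such that $\E[w]\le1-c/m(r)$ and $\E[fw]\le Cr/m(r)$ for all $\kappa\le\kappa_0$. For $\xi_{j+1}$ to lie in $\mathcal B$, its necklace must be glued inside $\mathcal B$ and must satisfy $\sum_if_i\min(u_i,1-u_i)\le r$. By Lemma~\ref{lem:spine}(i),
\begin{align*}
\E\big[e^{\kappa l_{j+1}}\1_{\{\xi_{j+1}\in\mathcal B\}}\,\big|\,\mathcal C_j\big]
&\le e^{\kappa l_j}\,\frac{2rl_j\wedge\rho_j}{\rho_j}\,\frac eS\sum_{h\ge0}\E\Big[\Big(\rho_j+\sum_{i\le h}f_i\Big)\prod_{i\le h}w_i\Big]\\
&\le Ce^{\kappa l_j}\,\frac{2rl_j\wedge\rho_j}{\rho_j}\,\frac{m(r)}S\,(\rho_j+r)\le C_\kappa\,v(r)\,e^{2\kappa l_j}.
\end{align*}
We iterate this $p$ times, starting from $\kappa=2^{-p}\kappa_0$. Since $l_0\le1$, the moment bound follows.

If some ball of radius $r$ has mass at least $x$, then a point sampled from the mass measure falls in it with probability at least $x$. The ball of radius $2r$ around this point then has mass at least $x$. Since $\xi_0$ is such a point and $v(r)\ge r^2$, Markov's inequality completes the proof.
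\end{proof}

\subsection{Volume of balls in the map}

Given $\LL$, the labels are a Gaussian field, defined up to an additive constant. Its Cameron--Martin norm is given by the energy $\mathscr E(\phi)=\int_\LL\phi'^2$. The variance of the difference of the labels of two points is their effective resistance, which is at least half their distance.

\begin{proof}[Proof of Proposition~\ref{prop:volume}\textup{(ii)}]
Fix a small $\eta>0$ and an integer $p\ge1$. Let $G$ be the event that all open $d_\LL$-balls of radius $r$ have mass at least $r^\eta v(r)$, and all those of radius $33r$ have mass at most $r^{-\eta}v(r)$. By Lemmas~\ref{lem:holder} and~\ref{lem:ball}, $\P(G^c)$ decays faster than any power of $r$. We fix a looptree in $G$.

For $\xi\in\LL$, we first build a bump function around $\xi$ by a standard resistance argument (see for instance~\cite{BCK05}). Take a maximal $2r$-separated family $(z_j)$ on the sphere of radius $16r$ around $\xi$. It has at most $r^{-2\eta}$ points. Let $\phi_j$ be the function of least energy with $\phi_j(\xi)=0$ and $\phi_j(z_j)=1$. Its energy is at most $1/(8r)$, so $\phi_j\ge1/2$ within distance $2r$ of $z_j$ by the Cauchy--Schwarz inequality. Let $\phi_\xi$ be equal to $(1-2\max_j\phi_j)_+$ inside the sphere and to $0$ outside. This function is continuous, $\phi_\xi(\xi)=1$, and $\mathscr E(\phi_\xi)\le r^{-1-2\eta}$.

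Given a continuous function on $\LL$, define points $y_1,\dots,y_p$ as follows. The point $y_j$ is the first minimiser, in contour order, outside the open balls of radius $33r$ around $y_1,\dots,y_{j-1}$. We stop if there is no point left. Say that the function \emph{covers} $\xi_1,\dots,\xi_p$ if these points all lie in the union of the balls of radius $33r$ around the $y_j$.

Set $\eps=r^{1/2+\eta}$ and $\phi=\max_{i\le p}\phi_{\xi_i}$. Suppose that the labels of $\xi_1,\dots,\xi_p$ are all at most $\min Z+\eps$. We claim that $Z'=Z-2\eps\phi$ covers them. Indeed, as long as some $\xi_i$ is not covered, the next point $y_j$ satisfies $Z'(y_j)<\min Z$. It therefore lies in the support of one of the $p$ bumps, and its ball removes that support entirely.

We have $\mathscr E(2\eps\phi)\le4p$. By the Cameron--Martin theorem and H\"older's inequality, given the points $\xi_i$,
\[\P(Z'\text{ covers them})\le C_{\eta,p}\,\P(Z\text{ covers them})^{1-\eta}.\]
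The points $y_j$ associated with $Z$ do not depend on the $\xi_i$. Averaging over the latter and using Jensen's inequality, we get on $G$
\[\E\big[\Leb\{Z\le\min Z+\eps\}^p\,\big|\,\LL\big]\le C_{\eta,p}\big(p\,r^{-\eta}v(r)\big)^{p(1-\eta)}\le C_{\eta,p}\big(r^{-3\eta}v(r)\big)^p.\]
Since $\eta$ and $p$ are arbitrary, \eqref{eq:scales} yields $\Leb\{Z\le\min Z+2\sqrt r\}\prec v(r)$. By Lemma~\ref{lem:finite}, this measure has the same law as that of the $D^*$-ball of radius $2\sqrt r$ around $U$. We pass to all centres as in the proof of Lemma~\ref{lem:ball}.
\end{proof}

\section{On geodesics}\label{sec:geod}

It remains to prove Proposition~\ref{prop:links}.

\subsection{The valleys of a geodesic}

Consider the map $M^N$ pointed at $x_\star$. Let $x_1,x_2$ be the vertices visited at the times $U_1,U_2$. The map has $e=\sum_i\lfloor N\theta_i\rfloor$ edges and $e-k+2$ vertices, so up to a total variation error which vanishes as $N\to\infty$, the vertices $x_1,x_2,x_\star$ are independent and uniform.

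With probability tending to $1$, the following holds: $x_1$ and $x_2$ are not pinch vertices, and no descending path started from $x_1$, $x_2$ or a pinch vertex meets another pinch vertex. Indeed, these vertices have at most $2k$ corners. If such a path existed, then one of these corners would have a smaller label than the whole contour arc that leads to it from another one. In the limit, these corners sit at distinct times, which are independent of the bridges. Just before each of these times, $Z$ follows a Brownian bridge and so takes smaller values.

This has two consequences, each with probability tending to $1$. First, the geodesic from $x_1$ to $x_\star$ is unique, and by symmetry so is the geodesic $\gamma$ from $x_1$ to $x_2$. Second, every pinch vertex on $\gamma$ is a local maximum of $\dgr(x_\star,\cdot)$ along $\gamma$.

A \emph{valley} is a vertex $x\ne x_\star$ in the interior of $\gamma$ at which $\dgr(x_\star,\cdot)$ has a local minimum along $\gamma$. Its \emph{left run} is the number of consecutive descending edges of $\gamma$ just before it. Its \emph{right run} is defined symmetrically. There are at most $k$ valleys.

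\begin{prop}\label{prop:valleys}
Let $\mathcal V_N(a)$ be the number of valleys with left run at least $a\sqrt{2N}$ if $\gamma$ is unique, and $0$ otherwise. There exists $\beta\in(0,1)$ such that, for every finite $\theta$ and every $a\le1$,
\[\limsup_{N\to\infty}\E[\mathcal V_N(a)]\le Ca^{\beta-1}.\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Cut $\gamma$ into pieces as in Lemma~\ref{lem:finite}. On the events above, every piece consists of the two runs of a valley, except possibly the first one, the last one, and one through $x_\star$. Divide the lengths of the pieces by $\sqrt{2N}$, truncate them at $\eps$, and add them up. By symmetry between $x_1$ and $x_2$, the mean of this sum is at most
\[3\eps+2\int_0^\eps\E[\mathcal V_N(a)]\dd a+o(1).\]
Since $\mathcal V_N\le k$, the upper limit of this quantity is at most $C\eps^\beta$. By Lemmas~\ref{lem:ident}(i) and~\ref{lem:finite}, any limit of the corresponding chains has cost $D^*(U_1,U_2)$. We conclude by Skorokhod's representation theorem and Fatou's lemma.
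\end{proof}

\subsection{Cutting the map at a valley}

Consider the continuum looptree with three points $\xi_0,\xi_1,\xi_2$. On leg $j$, the $g_j=\lfloor h_j/2\rfloor$ beads closest to the tip are called \emph{outer}, and the others \emph{inner}. Shift the labels of each leg, and of the trees it carries, so that its tip has label $0$. Let $Y^j_i$ be the label of the exit of its $i$-th bead. Let $\mu^j_i$ be the smallest label on its first $i$ beads and on the trees glued to them. Let $\mathcal E_a$ be the intersection of the following three events.
\begin{itemize}
\item[(F)] $Y^0_i\ge0$ for all $1\le i\le g_0$.
\item[(N)] $Y^1_i+Y^2_{i'}\ge\min(\mu^1_i,\mu^2_{i'})$ for all $1\le i\le g_1$ and $1\le i'\le g_2$.
\item[(R)] For all $1\le i\le g_1$, either $Y^1_i\ge0$ or $\mu^1_i\le-a$.
\end{itemize}

Let $R_j$ be the sum of $fu(1-u)$ over the inner beads of leg $j$. The legs cut the central loop $o$ into arcs of lengths $\theta_o\alpha_0,\theta_o\alpha_1,\theta_o\alpha_2$, where the arc with index $j$ is opposite to leg $j$. Put $\varpi=\alpha_0\alpha_1\alpha_2$ and
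\[\mathfrak d=\sum_{0\le i<j\le2}\Big(R_i+\frac{\theta_o\varpi}{\alpha_i}\Big)\Big(R_j+\frac{\theta_o\varpi}{\alpha_j}\Big).\]
By the star--triangle transformation, $\mathfrak d$ is the determinant of the covariance matrix of the two label differences between the three points where the outer parts of the legs end.

\begin{lem}\label{lem:cut}
We have $\limsup_{N\to\infty}\E[\mathcal V_N(a)]\le S\,\E[\mathfrak d^{-1/2}\1_{\mathcal E_a}]$.
\end{lem}

\begin{proof}
\emph{The injection.} Suppose that $\gamma$ is unique, and let $x$ be a valley. Relabel the map by
\[\ell(z)=\min_{p\in\{1,2,\star\}}\big(\dgr(x_p,z)-\dgr(x_p,x)\big).\]
Since the map is bipartite, $\ell$ changes by exactly one along each edge. We have $\ell(x)=0$ and $\ell(x_p)=-\dgr(x,x_p)$, and the local minima of $\ell$ are among $x_1,x_2,x_\star$. A descending path from $x$, continued as long as possible, is thus a geodesic from $x$ to one of these three vertices.

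Three edges descend from $x$: the two edges of $\gamma$, and the first edge of a fixed geodesic towards $x_\star$. They are distinct because $x$ is a valley. A descending path through the edge of $\gamma$ towards $x_1$ cannot end at $x_\star$, again because $x$ is a valley. It cannot end at $x_2$ because $\gamma$ is a geodesic. So it ends at $x_1$, and the same argument applies to $x_2$. A descending path through the third edge ends at $x_\star$, because $\gamma$ is unique.

Therefore the cactus associated with $\ell$ by Lemma~\ref{lem:bij} has three outer faces $F_1,F_2,F_\star$, and our three edges single out a corner of $x$ in each of them. Split $x$ into three vertices along these corners. This merges the three outer faces into one disk. We obtain a looptree with a good labelling and three marked corners, all with label $0$. These corners cut the contour into the former contours of $F_1$, $F_2$ and $F_\star$. We call $\xi_0$ the corner between $F_1$ and $F_2$, and for $j\in\{1,2\}$ we call $\xi_j$ the corner between $F_j$ and $F_\star$. Gluing the three corners back together recovers $(M^N,x_1,x_2,x_\star,x)$, so this operation is injective.

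\emph{Necessary conditions.} If $z$ has a corner in $F_p$, then following successors shows that $\dgr(z,x_p)=\ell(z)+\dgr(x,x_p)$. A pinch vertex $z$ between two loops of leg $0$ has corners in both $F_1$ and $F_2$. Hence $\dgr(x_1,x_2)\le\dgr(x_1,x_2)+2\ell(z)$, which is (F).

Next take such pinch vertices $z$ on leg $1$ and $z'$ on leg $2$. Let $\mu$ be the smallest label on the arc of $F_\star$ which joins them through the corner of $x$. By~\eqref{eq:merge}, going from $x_1$ to $x_2$ through $z$ and $z'$ takes at most
\[\dgr(x_1,x_2)+2\big(\ell(z)+\ell(z')-\mu+1\big)\]
steps. Hence $\ell(z)+\ell(z')\ge\mu-1$, which implies (N) up to the term $-1$.

Finally, suppose that $\ell(z)<0$, and let $\mu'$ be the smallest label on the arc of $F_1$ between $x$ and $z$ along leg $1$. The chain of successors of $x$ in $F_1$ is a geodesic to $x_1$, so it follows $\gamma$. By~\eqref{eq:merge}, the vertex $x'$ of $\gamma$ located $j=1-\mu'$ steps before $x$ is within distance $\ell(z)+j$ of $z$. Thus
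\[\dgr(x',x_\star)\le2\ell(z)+j+\dgr(x,x_\star)<j+\dgr(x,x_\star).\]
So the left run of $x$ is at most $-\mu'$. For the valleys counted by $\mathcal V_N(a)$, this gives (R) after rescaling.

\emph{Passing to the limit.} Since the $k\ge3$ faces are numbered, our objects have no symmetries. There are as many pointed maps as labelled looptrees up to a shift of the labels. The injection therefore gives
\[\E[\mathcal V_N(a)]\le\frac{e^3}{(e-k+2)^2}\,\P\big(\ell(\xi_0)=\ell(\xi_1)=\ell(\xi_2),\ \mathcal E_a^N\big)+o(1).\]
On the right, the labelled looptree and its three corners are uniform, and $\mathcal E^N_a$ denotes the discrete conditions on the outer beads. The prefactor is equivalent to $SN$.

Root the looptree at $\xi_0$. It is described by the parent of each loop, the positions of the base points and marked corners on their loops, and the order of the loops which share a base vertex. There are at most $k!$ such orders, and only one when the positions are distinct. The law of the rescaled positions is thus at most a constant, depending on $\theta$, times the uniform law on a grid, and it converges to the continuum law. The central loop is defined in all cases as the median, in the tree of loops, of the loops carrying the marked corners. When two positions coincide, we simply drop the condition $\mathcal E^N_a$.

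Condition on the looptree, and on the label increments of all loops except the central one and the inner beads. This determines whether $\mathcal E^N_a$ holds. The three labels are then equal if and only if a certain vector in $\mathbf Z^2$ takes a given value. This vector is a sum of independent contributions from the central loop and from the inner beads.

By the local limit theorem for the bridge on the central loop, $2N$ times the probability of this event is at most $C_\theta\prod_j(\alpha_j+1/N)^{-1/2}$, which is uniformly integrable. When the positions converge to distinct limits, the same theorem, and the convergence in law of the other contributions, show that its upper limit is at most $(2\pi\sqrt{\mathfrak d})^{-1}$, uniformly in the given value. The conditions (F), (N) and (R) are closed, so the upper limit of the probability of $\mathcal E^N_a$ given the looptree is at most that of $\mathcal E_a$. Fatou's lemma completes the proof.
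\end{proof}

\subsection{Shortcuts}

Conditions (F) and (R) alone would give a bound of order $\sqrt{Q(a^2)}/a$ in Proposition~\ref{prop:valleys}. This suffices when $Q(a^2)$ is polynomially small. Otherwise $Q$ is nearly constant at most scales, and we now show that (N) has a fair chance to fail at each of them.

\begin{lem}\label{lem:shortcut}
There exists $\beta_0>0$ with the following property. Let $0<y_0<y_1\le1$ and $q=Q(y_0^2)$. Consider two independent necklaces of i.i.d.\ marked beads, with starting labels in $[-y_0,y_0]$. Outside an event of probability at most $Cq^{-C}(y_0/y_1)^{\beta_0}$, there exists $y\in[y_0,y_1]$ such that on each necklace:
\begin{itemize}
\item one of the first $CSy_1^2/q$ beads has exit label at most $-y$;
\item on this bead and on all the previous ones, the mark is at most $y$, and the smallest label minus the mark is at least $-3y/2$.
\end{itemize}
\end{lem}

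\begin{proof}
We perform successive trials at scales of the form $2^iy_0$, starting from $y_0$. At the beginning of a trial at scale $y$, the current labels and the heights of all the revealed beads are at most $y$ in absolute value. The trial reveals $\lceil400\,m(y^2)\rceil$ more beads on each necklace. The next scale $y'$ is the smallest one which exceeds $y$ and bounds all the heights revealed so far. We stop when the scale exceeds $y_1$. Since $m(y^2)\le Sy^2/q$, at most $CSy_1^2/q$ beads are used.

\emph{Good scales.} Let $\delta=4^{1-p}$, where $p$ is a large universal integer. Call the scale $y$ \emph{good} if $A(\delta y^2)\ge Q(y^2)/4$, and \emph{bad} otherwise. At a bad scale,
\[Q(4^{-p}y^2)\le A(\delta y^2)+Q(\delta y^2)/4<Q(y^2)/2.\]
We multiply the ratios $Q(y^2)/Q(4^{-p}y^2)\ge1$ over all the scales in $[y_0,y_1]$. The product telescopes, so the number $n_{\mathrm{bad}}$ of bad scales satisfies
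\[2^{n_{\mathrm{bad}}}\le Q(4^{-p}y_0^2)^{-p}\le(4^p/q)^p.\]

\emph{One trial.} Let $y$ be good and write $m=m(y^2)$. Call a bead \emph{tame} if $f\le\delta y^2$ and if $\|b\|_\infty$ plus its mark is at most $y/2$. A bead fails to be tame with probability at most $C/m$. The step $Y_1$ across a bead has conditional variance $f/6$ given $f$. So by scaling, if $p$ is large enough,
\[\E[Y_1^2\1_{\{\text{tame}\}}]\ge\frac{A(\delta y^2)}{12S}\ge\frac{y^2}{48m}.\]
In particular a bead is tame with probability at least $1/(12m)$. Combined with the previous bound, this shows that it is tame with probability at least $e^{-C/m}$. All the beads of the trial are therefore tame with probability at least $c$.

Given this event, the steps are i.i.d., symmetric and bounded by $y/2$, and their total variance on each necklace is at least $8y^2$. By the Paley--Zygmund inequality, with probability at least $c$ both labels decrease by $2y$ or more. The conclusion of the lemma then holds at the first times of the trial when they are at most $-y$. We call this a success.

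\emph{Iteration.} At any scale, good or bad, we have $y'\le4\max(y,H)$, where $H$ is the largest height of the new beads measured from the labels at the beginning of the trial. By Lemma~\ref{lem:beads}(iv) and~\eqref{eq:scales}, the ratio $\chi=m(y'^2)/m(y^2)\ge1$ satisfies $\P(\chi>s)\le C/s$ for all $s\ge1$, conditionally on the past. Hence there is a universal $\beta_1>0$ such that the conditional expectation of $\chi^{\beta_1}\1_{\{\text{no success}\}}$ is at most $1$ at good scales, and at most $2$ at bad ones. Multiplying over the trials, the probability of having no success at all is at most
\[2^{n_{\mathrm{bad}}}\Big(\frac{m(y_0^2)}{m(y_1^2)}\Big)^{\beta_1}\le Cq^{-p-\beta_1}(y_0/y_1)^{2\beta_1}.\qedhere\]
\end{proof}

\subsection{Counting the valleys}

\begin{proof}[Proof of Proposition~\ref{prop:valleys}]
Put $r=a^2$ and $m=\lceil m(r)\rceil$. For $h=(h_0,h_1,h_2)$, put $t_j=(h_j+1)/S$ and $t=\max_jt_j$. By Lemmas~\ref{lem:cut} and~\ref{lem:spine}(ii), it suffices to bound
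\begin{equation}\label{eq:Gamma}
\Gamma=\frac1{S^2}\sum_h\sum_o\theta_o^2\,\E\Big[\1_{\{\text{distinct}\}}\,\mathfrak d^{-1/2}\,\rho\,\P(\mathcal E_a\mid\text{core})\Big].
\end{equation}
Here the beads are i.i.d., and the conditioning includes the labels on the core. Let $L$ be the total length of the inner beads, and $L_j$ that of the outer beads of leg $j$. We have
\[1+\rho\le2(1+L)\prod_j(1+L_j).\]
We shall bound $\rho\,\P(\mathcal E_a\mid\text{core})$ by $1+\rho$ times a function of the outer beads. We then keep only the constraint that the inner beads are distinct, so that the expectation factorises.

\medskip\noindent\emph{Step 1: the inner beads.} Let $G\ge0$ be a function of the inner beads. We claim that
\begin{equation}\label{eq:inner}
\sum_o\theta_o^2\,\E[\mathfrak d^{-1/2}G]\le C\,\|G\|_2\,(t_0t_1t_2)^{-1/3}.
\end{equation}
For $i\ne j$, the determinant $\mathfrak d$ is at least each of $\theta_o^2\varpi$, $R_i\theta_o\varpi$, $R_j\theta_o\varpi$ and $R_iR_j$. Hence $\mathfrak d\ge\varpi(\theta_o\vee R_i)(\theta_o\vee R_j)$, and taking the geometric mean over the three pairs,
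\[\mathfrak d^{-1/2}\le\varpi^{-1/2}\prod_j(\theta_o\vee R_j)^{-1/3}.\]
The variable $\varpi$ is independent of the beads, and $\E[\varpi^{-1/2}]$ is a finite constant. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:beads}(ii), and the identity $-\lambda'(x)=A(x)/x^2$,
\[\sum_o\theta_o^2\,\E\Big[\frac G{\theta_o\vee R_j}\Big]=\int_0^\infty\frac{A(x)}{x^2}\,\E[G\1_{\{R_j\le x\}}]\dd x\le C\|G\|_2\int_0^\infty e^{-ct_j\lambda}\dd\lambda\le\frac{C\|G\|_2}{t_j}.\]
H\"older's inequality now gives~\eqref{eq:inner}. We apply it to $G_0=(1+L)\1_{\{\text{the inner beads are distinct}\}}$, for which Lemma~\ref{lem:beads}(i) gives $\|G_0\|_4\le Ce^{-ct}$.

\medskip\noindent\emph{Step 2: conditions \textup{(F)} and \textup{(R)}.} The $i$-th bead of leg $0$ is independent of the previous ones. So by Lemma~\ref{lem:beads}(iii),
\begin{equation}\label{eq:F}
\E[(1+L_0)\1_{\mathrm{(F)}}]\le(1+g_0)^{-1/2}+2\sqrt{g_0}/S\le C(1+t)(St_0)^{-1/2}.
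\end{equation}

On leg $1$, let $\tau$ be the first index such that $Y^1_i<0$, and let $T=\tau\wedge m\wedge g_1$. Then $\E[T]\le2\sqrt m$. For the first $T$ beads of this leg, let $l$ be their total length, $H$ the largest absolute value of their labels, and $\Delta$ their depth. For $y\le1$, set
\[\pi(y)=\1_{\{H\ge y/2\}}+\min(1,l/y^2).\]
By Lemma~\ref{lem:depth},
\[\rho\,\P(H+\Delta\ge y\mid\text{core})\le C(1+\rho)\,\pi(y).\]
By Lemma~\ref{lem:beads}(iv) and Wald's identity, and since $\E[l]=\E[T]/S$ and $m(y^2)\le S$,
\begin{equation}\label{eq:pi}
\E[(1+l)\,\pi(y)]\le C\sqrt m/m(y^2).
\end{equation}

Condition (R) implies that $\tau>T$ or $H+\Delta\ge a$. With $\Pi=\1_{\{\tau>T\}}+\pi(a)$, we thus have
\begin{equation}\label{eq:crude}
\rho\,\P(\mathcal E_a\mid\text{core})\le C(1+\rho)\1_{\mathrm{(F)}}\Pi.
\end{equation}
By Lemma~\ref{lem:beads}(iii) and~\eqref{eq:pi}, we have $\E[(1+l)\Pi]\le C(m^{-1/2}+(St_1)^{-1/2})$. The beads after time $T$ are again i.i.d., so
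\begin{equation}\label{eq:R}
\E[(1+L_1)(1+L_2)\Pi]\le C(1+t)^2\big(m^{-1/2}+(St_1)^{-1/2}\big).
\end{equation}

\medskip\noindent\emph{Step 3: condition \textup{(N)}.} Let $\eta\in(0,1/100)$ be a universal constant, to be chosen small. In this step we assume that $r$ is below a small universal constant and that
\begin{equation}\label{eq:nondeg}
Q(r)\ge r^\eta\qquad\text{and}\qquad t_1,t_2\ge r^{1/8}.
\end{equation}
We have $L\ge R_1$ and $\lambda(r^{1/5})\ge r^{\eta-1/5}$. Lemma~\ref{lem:beads}(ii) then gives $\P(L<r^{1/5})\le C\exp(-cr^{1/8+\eta-1/5})$, whence
\begin{equation}\label{eq:smallL}
\|G_0\1_{\{L<r^{1/5}\}}\|_2\le Cre^{-ct}.
\end{equation}

Suppose now that $L\ge r^{1/5}$, and set $y_0=r^{1/4}$ and $y_1=r^{1/8}$. Given the core, first reveal the trees glued to the first $T$ beads of leg $1$. Then reveal the trees on the other outer beads of legs $1$ and $2$, one bead at a time. At each stage, what remains is a uniform forest on root loops of total length at least $L$. By Lemma~\ref{lem:depth}, the depth of the next bead is at least $y$ with conditional probability at most $(C_0+2)f/y^2$, for every $y\le\sqrt L$. We can therefore give these beads marks with the following two properties. The marks are built from i.i.d.\ uniform variables, independent of the core and of the trees on the first $T$ beads. The depth of each bead is at most its mark whenever this mark is less than $\sqrt L$.

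Apply Lemma~\ref{lem:shortcut} to leg $1$ after time $T$ and to leg $2$. There are enough outer beads for this: by~\eqref{eq:nondeg} we have $1\le m\le2Sr^{1-\eta}$ and $Sy_1^2/q\le Sr^{1/4-\eta}$, whereas $St_1,St_2\ge Sr^{1/8}$. Suppose that $H+\Delta<y_0$ and that the conclusion of the lemma holds. Since $y_1<\sqrt L$, there are then indices $i,i'$ such that
\[Y^1_i+Y^2_{i'}\le-2y<-3y/2\le\min(\mu^1_i,\mu^2_{i'}),\]
so (N) fails.

Let $\mathcal N$ be the probability, over the marks only, that the conclusion of the lemma fails, and set $\mathcal N=0$ if $H\ge y_0$. This is a function of the outer beads of legs $1$ and $2$. We have shown that, on the event $\{L\ge r^{1/5}\}$,
\begin{equation}\label{eq:fine}
\rho\,\P(\mathcal E_a\mid\text{core})\le C(1+\rho)\1_{\mathrm{(F)}}\big(\pi(y_0)+\Pi\mathcal N\big).
\end{equation}
Choose $\eta$ so small that the bound of Lemma~\ref{lem:shortcut} is at most $Cr^{\beta_0/16}$. It bounds the conditional expectation of $\mathcal N^2\le\mathcal N$ given the first $T$ beads. We also have $m(r)/m(y_0^2)\le r^{1/2-\eta}$. Using~\eqref{eq:pi} for the first term and the conditional Cauchy--Schwarz inequality for the second, we get
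\begin{equation}\label{eq:N}
\E\big[(1+L_1)(1+L_2)(\pi(y_0)+\Pi\mathcal N)\big]\le C(1+t)^2\,m^{-1/2}\,r^c.
\end{equation}

\medskip\noindent\emph{Step 4: summation.} When Step 3 applies, we use~\eqref{eq:fine} and~\eqref{eq:N} on $\{L\ge r^{1/5}\}$, and~\eqref{eq:crude}, \eqref{eq:R} and~\eqref{eq:smallL} on its complement. Otherwise we use~\eqref{eq:crude} and~\eqref{eq:R}. Recall~\eqref{eq:inner} and~\eqref{eq:F}, and note that $m^{-1/2}\le S^{-1/2}\sqrt{Q(r)}/a$. Then~\eqref{eq:Gamma} yields
\[\Gamma\le\frac C{S^3}\sum_h\frac{e^{-ct}}{(t_0t_1t_2)^{1/3}\,t_0^{1/2}}\bigg(\frac1{t_1^{1/2}}+\frac{\sqrt{Q(r)}}a\Big(r^c+\1_{\{Q(r)<r^\eta\}}+\1_{\{t_1\wedge t_2<r^{1/8}\}}\Big)\bigg).\]
The summand is nonincreasing in each $t_j\in\{1/S,2/S,\dots\}$. So $S^{-3}$ times the sum is at most the corresponding integral over $(0,\infty)^3$. The singularities at $0$ have exponents $5/6$ or $1/3$, and are integrable. Since $Q\le1$, we conclude that
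\[\Gamma\le C+\frac Ca\big(r^c+r^{\eta/2}+r^{1/12}\big)\le Ca^{\beta-1}\]
for a universal $\beta\in(0,1)$.
\end{proof}

\appendix
\section{Proof of the lemma on identifications}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
(i) The costs converge because $Z^j\to Z$ uniformly. Suppose that $s_j\to s$ and $t_j\to t$ with $s<t$, and that $s_j$ and $t_j$ are identified by $X^j$ at a level $y_j$. Along a subsequence, $y_j$ converges to some $y$. The Skorokhod convergence shows that $y\in\{X_{s-},X_s\}\cap\{X_{t-},X_t\}$ and that $X\ge y$ on $[s,t)$. Since $X_{t-}\le X_t$, we get $X_{t-}=y$, and so $s\sim t$.

(ii) Since $D\le D_Z$, it suffices to show that $s\sim t$ implies $D(s,t)=0$. Call $w\in(0,1)$ a time of local minimum if $X\ge X_{w-}$ on a neighbourhood of $w$. We first claim that, almost surely,
\begin{equation}\label{eq:distinct}
\parbox{.85\linewidth}{$X_{w-}\ne X_{s-}$ whenever $w$ is a time of local minimum and $s\ne w$ is a jump time or a time of local minimum.}
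\end{equation}
It suffices to prove this for the bridge $B$, viewed on the circle. If $\theta_0=0$ and there are finitely many jumps, then the local minima occur at jump times, and the law of $B_{\tau_i-}-B_{\tau_j-}$ has no atom for $i\ne j$.

In the other cases, take two disjoint closed arcs with rational endpoints. Condition on the jumps in these arcs and on the increments of $\mathbf b$ inside them. Up to a known constant, the increment of $B$ across one of the two gaps between the arcs is a sum of independent centred terms. These include a nondegenerate Gaussian variable, or infinitely many nonzero multiples of centred Bernoulli variables with a common parameter in $(0,1)$. By L\'evy's theorem on infinite convolutions, this increment has no atom. So the infimum of $B$ over one arc differs from the infimum over the other, and from all the left limits at jump times in the other. This proves~\eqref{eq:distinct}.

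Assume now that the convergence of Proposition~\ref{prop:known} holds almost surely. Let $s<t$ with $s\sim t$, and let $y=X_{t-}$. By~\eqref{eq:distinct}, there is at most one $w\in(s,t)$ with $X_{w-}=y$. Splitting the interval at this time if it exists, we may assume that there is none. Then the infimum of $X$ over any compact subinterval of $(s,t)$ exceeds $y$.

Suppose first that $X_s=y$. Take continuity times $s<s_1<t_1<t$. Then take a continuity time $s_0\in(s,s_1)$ with $X_{s_0}<\inf_{[s_1,t_1]}X$. Let $i_n$ minimise $W$ on $[e_ns_0,e_nt_1]$. For large $n$ we have $i_n\le e_ns_1$, and $W(i_n)/\sigma_n$ converges to a limit larger than $y$. The downward steps of $W$ have size one, so $W$ returns to the level $W(i_n)$ at some time in $[e_nt_1,e_nt]$. The first such time gives a corner of the same vertex as $i_n$. Hence $D$ vanishes at a point of $[s,s_1]\times[t_1,t]$. Letting $s_1\downarrow s$ and $t_1\uparrow t$, we get $D(s,t)=0$.

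Suppose finally that $X_s>X_{s-}=y$. By~\eqref{eq:distinct}, either $t=1$, or $X$ takes values below $y$ immediately after $t$. Let $i_n$ be the time just before the jump of $W$ which converges to that of $X$ at $s$. Let $j_n$ be the first return of $W$ to the level $W(i_n)$. Then $i_n/e_n\to s$ and $j_n/e_n\to t$, and the two corners belong to the same vertex. Again $D(s,t)=0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BCK05} M.~T. Barlow, T.~Coulhon and T.~Kumagai. Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs. \emph{Comm. Pure Appl. Math.} 58 (2005), 1642--1677.

\bibitem{BM17} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces I: Brownian disks. \emph{Probab. Theory Related Fields} 167 (2017), 555--614.

\bibitem{BM22} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces II. Orientable surfaces. Preprint, 2022.

\bibitem{BR} A.~Blanc-Renaudie. Looptree, fennec, and snake of ICRT. arXiv:2203.10891.

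\bibitem{BDG04} J.~Bouttier, P.~Di~Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11 (2004), R69.

\bibitem{BFG14} J.~Bouttier, \'E.~Fusy and E.~Guitter. On the two-point function of general planar maps and hypermaps. \emph{Ann. Inst. Henri Poincar\'e D} 1 (2014), 265--306. arXiv:1312.0502.

\bibitem{CP00} M.~Camarri and J.~Pitman. Limit distributions and random trees derived from the birthday problem with unequal probabilities. \emph{Electron. J. Probab.} 5 (2000), no.~2.

\bibitem{Cha10} G.~Chapuy. The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees. \emph{Probab. Theory Related Fields} 147 (2010), 415--447.

\bibitem{CMR} N.~Curien, G.~Miermont and A.~Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566.

\bibitem{Fel71} W.~Feller. \emph{An introduction to probability theory and its applications}, Vol.~II, second edition. Wiley, 1971.

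\bibitem{Kal73} O.~Kallenberg. Canonical representations and convergence criteria for processes with interchangeable increments. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 27 (1973), 23--36.

\bibitem{KM} I.~Kortchemski and C.~Marzouk. Random L\'evy looptrees and L\'evy maps. arXiv:2402.04098.

\bibitem{LG13} J.-F. Le~Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013), 2880--2960.

\bibitem{LGM11} J.-F. Le~Gall and G.~Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.} 39 (2011), 1--69.

\bibitem{Mar22} C.~Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. \emph{Ann. H. Lebesgue} 5 (2022), 317--386. Numbering as in arXiv:1903.06138.

\bibitem{Mar24} C.~Marzouk. Scaling limits of random looptrees and bipartite plane maps with prescribed large faces. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024). arXiv:2202.08666.

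\bibitem{Mie09} G.~Miermont. Tessellations of random maps of arbitrary genus. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 725--781.

\bibitem{Mie13} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013), 319--401.

\end{thebibliography}

\end{document}
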